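\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\zero}{\mathbf 0}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\err}{\operatorname{err}}

\title[The Paley problem on the real line]{The Paley problem on the real line: a planar estimate implies decay in every positive dimension}
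\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the real counterpart of the Paley graph conjecture: the integral of $|x-y|^{iT}$ against two Frostman measures of any positive dimension decays like a power of $T$. The same holds for every analytic phase of large rank. The decay comes from a mean value estimate for fractal measures on the moment curve in $\R^n$, which we deduce from the planar Furstenberg set estimate by slicing.
\end{abstract}

\maketitle

\section{Introduction}

We consider bilinear oscillatory integrals against two arbitrary fractal measures, together with a mean value estimate on the moment curve. Our main result is that a sufficiently nonlinear phase produces cancellation however small the dimension of the measures is. The only deep input is an incidence theorem in the plane. We lift it to higher dimensions by the slicing scheme that Gan \cite{Gan} used for Furstenberg sets in prime fields.

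\subsection{Background}

\subsubsection{The Paley problem}\hfill

Let $\chi$ be a non-trivial multiplicative character modulo a large prime $p$. The Paley graph conjecture (see \cite{CG}) predicts that for every $s>0$ there is $\e>0$ such that
\[ \Big|\sum_{a\in A}\sum_{b\in B}\chi(a-b)\Big|\le p^{-\e}\,\#A\,\#B \]
whenever $\#A,\#B\ge p^s$. Orthogonality proves this for $s>1/2$.

Over $\R$, the characters are $|x|^{iT}$, the frequency $T$ takes the place of $p$, and sets of size $p^s$ become $s$-dimensional Frostman measures. For general measures, H\"ormander's $L^2$ estimate gives the bound $T^{1/2-s}$ away from the diagonal, so the threshold is again $1/2$.

Below this threshold, decay is known when the measures have additional structure. Bourgain and Dyatlov \cite{BD} treated limit sets of convex co-compact hyperbolic surfaces. Their exponent depends only on the dimension, and their proof relies on the group that generates the set. Dyatlov and Jin \cite{DJ} treated Ahlfors--David regular measures, with an exponent depending on the regularity constant. For arbitrary measures of small dimension, decay is known for the phase $x_1\cdots x_k$ with many variables \cite{B10,OSS}.

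With two arbitrary measures, the phase $xy$ gives no decay when $s\le1/2$. The phase $xy+x^2y^2$ gives decay for $s>1/3$, by \eqref{OPP} below and H\"older's inequality. We know of no earlier estimate, for any phase, that covers all pairs of measures of an arbitrarily small given dimension.

The discrete relatives of these problems are two-source extractors \cite{B05}. Extractors with exponentially small error at every positive entropy rate were recently found by Li \cite{Li} and by Lewko \cite{Lew}, who uses the Vinogradov system in finite fields.

\subsubsection{Fractal measures on curves}\hfill

Let $\mu$ be an $s$-dimensional Frostman measure on $[0,1]$. Using the Furstenberg set estimate of Ren and Wang \cite{RW}, which builds on \cite{OS}, Orponen, Puliatti and Py\"or\"al\"a \cite{OPP} proved that for every $\e>0$ there is $p$ such that
\begin{equation}\label{OPP}
\int_{|\xi|\le T}\Big|\int e^{i(\xi_1x+\xi_2x^2)}\,d\mu(x)\Big|^p d\xi\lesssim T^{2-\min\{3s,1+s\}+\e}.
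\end{equation}
The exponent is sharp. In $\R^n$, the corresponding integral is known to be $O(T^\e)$ for measures that avoid hyperplanes at most scales \cite{Kh}, and for self-similar measures on non-degenerate curves \cite{AO}. A general Frostman measure may look like a point mass on long ranges of scales, and these results do not apply to it. For other recent uses of the planar theorem in higher dimensions, see \cite{CCLLMS,CSWZ,CS}.

\subsection{The problems for arbitrary measures}

We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $s,n,\Phi$ and the other fixed parameters, but not on the scale, the frequency or the measures. Balls are closed, and $\log=\log_2$ in all entropy computations.

\subsubsection{Oscillatory integrals}

\begin{definition}[$(T,s)$-measure]
Let $T\ge1$ and $s\in(0,1]$. A positive Borel measure $\mu$ on $[0,1]$ is a $(T,s)$-measure if $\mu(B(x,\varrho))\le\varrho^s$ for all $x$ and all $\varrho\ge1/T$.
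\end{definition}

Such a measure has mass at most $1$. The real Paley problem is the following.

\begin{question}
Let $s>0$. Does the kernel $|x-y|^{iT}$ have power decay against all pairs of $(T,s)$-measures?
\end{question}

The answer is yes.

\begin{theorem}[Paley estimate]\label{paley}
For every $s\in(0,1]$ there is $\e=\e(s)>0$ such that for all $T\ge1$ and all $(T,s)$-measures $\mu,\nu$,
\[ \Big|\iint |x-y|^{iT}f(x)g(y)\,d\mu(x)\,d\nu(y)\Big|\lesssim T^{-\e}\|f\|_{L^2(\mu)}\|g\|_{L^2(\nu)}. \]
\end{theorem}

On the diagonal, the kernel may be given any value of modulus at most $1$. We define the \emph{rank} of a real-analytic function $\Phi(x,y)$ on a rectangle to be the dimension of the span of the functions $\partial_x\partial_y\Phi(x,\cdot)$.

\begin{theorem}[General phases]\label{phase}
For every $s\in(0,1]$ there is $k=k(s)$ with the following property. If $\Phi$ is real-analytic near $[0,1]^2$ and has rank at least $k$, then there is $\e=\e(s,\Phi)>0$ such that for all $T\ge1$ and all $(T,s)$-measures $\mu,\nu$,
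\[ \Big|\iint e^{iT\Phi(x,y)}f(x)g(y)\,d\mu(x)\,d\nu(y)\Big|\lesssim T^{-\e}\|f\|_{L^2(\mu)}\|g\|_{L^2(\nu)}. \]
\end{theorem}

\begin{remark}
The rank has to grow as $s\to0$. The phase $(x+y)^d$ has rank $d-1$. If $T=2\pi N^d$, then the uniform measure on $N^{-1}\Z\cap[0,1)$ is a bounded multiple of a $(T,1/d)$-measure, and $e^{iT(x+y)^d}=1$ on the product of the supports.
\end{remark}

The first consequence is a fractal uncertainty principle. It extends the gain over the volume bound $h^{1/2-s}$, obtained in \cite{BD} for limit sets, to sets with no group structure and no regularity.

\begin{corollary}\label{fup}
Let $0<h\le1$. Suppose $A_1,A_2\subset[0,1]$ are measurable and $|A_i\cap B(x,\varrho)|\le Ch^{1-s}\varrho^s$ for all $x$ and $\varrho\ge h$. Then the operator with kernel $h^{-1/2}|x-y|^{i/h}$ has norm $\lesssim Ch^{1/2-s+\e(s)}$ from $L^2(A_2)$ to $L^2(A_1)$.
\end{corollary}

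\begin{corollary}\label{fdim}
Let $\Phi$ be real-analytic and of infinite rank on an open rectangle $I\times J$. If $A\subset I$ and $B\subset J$ are Borel sets of positive Hausdorff dimension, then $\Phi(A\times B)$ has positive Fourier dimension. In particular, this holds for $\log(A+B)$, $\sqrt{A+B}$ and $1/(A+B)$ when $A,B\subset(0,\infty)$.
\end{corollary}

\subsubsection{The moment curve}\hfill

Let $\ga(x)=(x,x^2,\dots,x^n)$. The next theorem drives the results above. It says that the trivial exponent $n$ can be replaced by $o(n)$.

\begin{theorem}[Mean value estimate]\label{mean}
Let $s\in(0,1]$ and $\eta>0$. For every $n\ge n_0(s,\eta)$ there is $p=p(s,\eta,n)$ such that for all $T\ge1$ and all $(T,s)$-measures $\mu$,
\[ \int_{\xi\in\R^n,\ |\xi|\le T}\Big|\int e^{i\xi\cdot\ga(x)}\,d\mu(x)\Big|^p d\xi\lesssim T^{\eta n}. \]
\end{theorem}

It follows from an incidence estimate for translates of $\ga$. For $\de\in2^{-\mathbb N}$, let $\ga_\de(x)\in\de\Z^n$ be obtained by rounding down each coordinate of $\ga(x)$.

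\begin{theorem}[Incidence estimate]\label{inc}
Let $s\in(0,1]$ and $\eta>0$. For every $n\ge n_0(s,\eta)$ there is $\e>0$ such that the following holds for all small $\de\in2^{-\mathbb N}$. Let $\mu$ be a probability measure on $\de\Z\cap[0,1)$ with $\mu(B(x,\varrho))\le\de^{-\e}\varrho^s$ for all $x$ and $\varrho\ge\de$. If a finite non-empty set $E\subset\de\Z^n$ satisfies
\begin{equation}\label{manyinc}
\sum_x\mu(x)\,\#\{y\in E: y+\ga_\de(x)\in E\}\ge\de^{\e}\#E,
\end{equation}
then $\#E\ge\de^{-(1-\eta)n}$.
\end{theorem}

\begin{remark}
Arithmetic progressions show that the exponent in Theorem \ref{mean} cannot be smaller than $\sum_{j\le n}\max\{1-js,0\}$. For $n=2$, this is the exponent in \eqref{OPP}. We do not prove that it is the true exponent for $n\ge3$. Our proof uses compactness and gives no explicit value for $n_0$, $k(s)$ or $\e(s)$. It also uses many scales, so it says nothing about the Paley graph conjecture modulo a prime.
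\end{remark}

\subsection{Strategy of the proof}

Gan's scheme \cite{Gan} has three steps: pigeonhole until all slices look alike, apply a planar estimate inside the slices, and solve an optimization problem for the resulting exponents. We describe informally how it applies to Theorem \ref{inc}.

Write the points of $E$ in the basis $\ga'(x),\dots,\ga^{(n)}(x)$, for a typical $x$. Suppose for a moment that $E$ is a product of sets of dimensions $e_1,\dots,e_n$ in these coordinates. Since $E$ contains many pieces of translates of $\ga$, we have $e_1\ge s$. A small change of $x$ adds a multiple of the $j$-th coordinate to the $(j+1)$-th. After slicing away the other coordinates, we therefore see a family of projections of a planar set of dimension $t=e_j+e_{j+1}$. The planar theorem gives $e_{j+1}\ge\min\{t,\frac{s+t}2,1\}$, that is,
\[ e_j>0\quad\Longrightarrow\quad e_{j+1}\ge\min\{e_j+s,1\}. \]
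So all but boundedly many coordinates are full.

Two difficulties arise that are absent from prime fields. First, $E$ need not be a product. We handle this by recording its entropy in boxes of all shapes, as in the multislicing of B\'enard and He \cite{BH}; the boxes are the planks adapted to $\ga$ that appear in \cite{GGW}. In the limit $n\to\infty$, a product structure appears on short ranges of scales. Second, $e_j$ depends on the scale, and the recursion is useless at a scale where every $e_j$ vanishes. To rule out such scales, we count the entropy in a triangle of pairs (coordinate, scale) in two ways, along slanted lines and along horizontal lines. This is Lemma \ref{triangle}, the main new step.

The passage from Theorem \ref{mean} to Theorem \ref{phase} follows Vinogradov's method for exponential sums. We apply H\"older's inequality and replace the phase by its Taylor polynomial on short intervals.

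\subsection{Structure of the paper}

Section \ref{sec2} defines profiles and collects some lemmas. Theorem \ref{inc} is proved in Sections \ref{sec3} and \ref{sec4}, and Theorem \ref{mean} in Section \ref{sec5}. Theorems \ref{paley} and \ref{phase} and their corollaries are proved in Section \ref{sec6}.

\section{Preliminary}\label{sec2}

Until the end of Section \ref{sec4}, fix $s\in(0,1]$ and put
\[ \si=\frac s2,\qquad \bP(t)=\min\Big\{t,\frac{\si+t}2,1\Big\}. \]

\subsection{The planar estimate}

A family $\cP$ of dyadic $\rho$-squares is a $(\rho,t,C)$-set if every ball of radius $\varrho\ge\rho$ meets at most $C\varrho^t\#\cP$ of them. A dyadic $\rho$-tube is the union of the lines $y=\xi x+w$ with $(\xi,w)$ in a dyadic $\rho$-square of $[-1,1)^2$. We identify the tube with that square.

\begin{theorem}[{Ren--Wang \cite[Theorem 4.1]{RW}}]\label{RW}
For $t\in(0,2]$ and $\e>0$ there is $\theta=\theta(\si,t,\e)>0$ such that the following holds for all small dyadic $\rho$. Let $\cP$ be a non-empty $(\rho,t,\rho^{-5\theta})$-set in $[0,1)^2$. For each $p\in\cP$, let $\cT(p)$ be a $(\rho,\si,\rho^{-5\theta})$-set of dyadic $\rho$-tubes meeting $p$, with $\#\cT(p)\sim N$. Then
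\[ \#\bigcup_{p\in\cP}\cT(p)\gtrsim\rho^{-\bP(t)+\e}N. \]
\end{theorem}

\subsection{Definition of a profile}

We call $r\in[0,1]^n$ a \emph{pattern}. It has \emph{slope at most $b$} if $r_{j+1}-r_j\le b$ for all $j<n$. Let $u_1,\dots,u_n$ be the standard basis, and let $\one=(1,\dots,1)$. Given $F:[0,1]^n\to\R$, write $\De(r,r')=F(r')-F(r)$. Given $\varphi:[0,1]\to\R$, call $b\in[0,1)$ \emph{good} if
\[ \varphi(b+v)-\varphi(b)\ge\si v\qquad(0\le v\le1-b). \]

\begin{definition}[Profile]
The pair $(F,\varphi)$ is an $n$-profile if the following hold whenever the patterns involved lie in $[0,1]^n$ and $v\ge0$.
\begin{enumerate}
\item[(P1)] $\varphi$ is nondecreasing and $1$-Lipschitz, $\varphi(0)=0$, and $\varphi(b)\ge sb$.
\item[(P2)] $0\le\De(r,r+vu_j)\le v$, and this quantity is nonincreasing in $r_i$ for each $i\ne j$.
\item[(P3)] If $r_1=a$ and $r$ has slope at most $a$, then $\De(r,r+vu_1)\ge\varphi(a+v)-\varphi(a)$.
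\item[(P4)] Let $b$ be good and $1\le m\le l\le n$. Let $r$ have slope at most $b$, with $r_j=r_1+(j-1)b$ for $j\le l$. Put $r'=r+v(u_1+\dots+u_l)$ and $r''=r'-v(u_1+\dots+u_m)$. Then
\[ \De(r,r')\ge\lfloor l/m\rfloor\,\De(r'',r'). \]
\item[(P5)] Let $b>0$ be good and $j<n$. Let $r$ have slope at most $b$, with $r_1=\dots=r_j=a$, $r_{j+1}=a+b$ and $a+2b\le1$. Let $t,\e,\theta$ be as in Theorem \ref{RW}. If
\[ \De(r,r+v(u_j+u_{j+1}))\ge tv-\theta b\qquad\text{for all }v\in[0,b], \]
then $\De(r,r+bu_{j+1})\ge(\bP(t)-\e)b$.
\end{enumerate}
\end{definition}

By (P1), $b=0$ is good.

\subsection{Useful lemmas}

Let $\de=2^{-R}$, and write $[z]_v=\lfloor\de^{-v}z\rfloor$, coordinatewise if $z$ is a vector. All random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information. Two random variables are \emph{equivalent} if each determines the other up to $O(1)$ possibilities; interchanging them changes entropies by $O(1)$. In particular, exponents such as $vR$ may be rounded to nearby integers. We do this without comment.

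For $x\in\R$ and $y\in\R^n$, define the Taylor coordinates
\[ t_j(x,y)=\sum_{i=1}^j\binom ji(-x)^{j-i}y_i. \]
They are linear in $y$, and $t_1(x,y)=y_1$. The binomial theorem gives
\begin{equation}\label{taylor}
t_j(x,\ga(x')-\ga(x))=(x'-x)^j,\qquad t_j(x',y)=\sum_{i=1}^j\binom ji(x-x')^{j-i}t_i(x,y).
\end{equation}
For a pattern $r$, put $\La_r(x,y)=([t_j(x,y)]_{r_j})_{j\le n}$. If $r$ has slope at most $b$, then $r_j\le r_i+(j-i)b$ for $i\le j$. Hence, by \eqref{taylor},
\begin{equation}\label{base}
\text{for fixed }x,x'\text{ with }|x-x'|\le\de^b,\quad \La_r(x,y)\text{ and }\La_r(x',y)\text{ are equivalent.}
\end{equation}

\begin{lemma}\label{indep}
If $X_*$ is a function of $X$, and $A,A'$ are functions of $(X_*,Y)$, then
\[ H(A\mid A',X)\ge H(A\mid A',X_*)-I(X;Y\mid X_*)\ge H(A\mid A',X_*)-I(X;Y). \]
\end{lemma}
\begin{proof}
By the chain rule, $I(A;X\mid A',X_*)\le I(Y;X\mid A',X_*)\le I(Y;X\mid X_*)\le I(Y;X)$.
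\end{proof}

\begin{lemma}\label{trans}
Let $hm\le l$, and let $\xi_1,\dots,\xi_h\in[0,1]$ be $\omega$-separated, where $0<\omega\le1$. Define $\pi_\xi(z)=(t_j(\xi,z))_{m<j\le l}$ for $z\in\R^l$. Then every random vector $Z$ in $\R^l$ satisfies
\[ H([Z]_v)\ge\sum_{i=1}^hH\big([Z]_v\mid[\pi_{\xi_i}Z]_v\big)-O_l(\log(2/\omega)). \]
\end{lemma}
\begin{proof}
By \eqref{taylor}, the kernel $L_i$ of $\pi_{\xi_i}$ is spanned by $\ga'(\xi_i),\dots,\ga^{(m)}(\xi_i)$, where $\ga$ is now the moment curve in $\R^l$. The first $hm$ coordinates of these $hm$ vectors form a confluent Vandermonde matrix. Its determinant is a nonzero constant times $\prod_{i<i'}(\xi_i-\xi_{i'})^{m^2}$. Adding $u_{hm+1},\dots,u_l$, we get a basis whose inverse matrix has norm $\lesssim\omega^{-O(1)}$.

Let $Z^1,\dots,Z^h,Z^0$ be the blocks of coordinates of $Z$ in this basis, with $Z^i$ corresponding to $L_i$. The chain rule gives
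\[ H([Z^0]_v,\dots,[Z^h]_v)\ge\sum_{i=1}^hH\big([Z^i]_v\mid[Z^{i'}]_v,\ i'\ne i\big). \]
Each term differs from the corresponding term in the statement by $O(\log(2/\omega))$.
\end{proof}

In the next lemma, $R\to\infty$ along a sequence. We call $A$ \emph{uniform} if each of its values has probability $2^{-H(A)+o(R)}$. If $A$ and $(A,A')$ are uniform, then, given any value of $A$, the variable $A'$ takes $2^{H(A'|A)+o(R)}$ values, each with conditional probability $2^{-H(A'|A)+o(R)}$.

\begin{lemma}[Pigeonholing]\label{pig}
Suppose all atoms of a finite probability space have probability at least $\de^{O(1)}$. Let $\cA$ be a family of $o(R/\log R)$ random variables. Then there is an event of probability $\de^{o(1)}$ such that, after conditioning on it, every $A\in\cA$ is uniform.
\end{lemma}
\begin{proof}
For an atom $\omega$, let $h_A(\omega)=\lfloor-\log\Pr(A=A(\omega))\rfloor$. All the $h_A$ are constant on some event $\Omega_0$ of probability $\lambda\ge R^{-O(\#\cA)}=\de^{o(1)}$. On $\Omega_0$, the variable $A$ takes at most $2^{h_A+1}$ values, each of mass at most $2^{-h_A}$. As long as some non-empty fibre of some $A$ has remaining mass less than $\lambda2^{-h_A-2}/\#\cA$, delete that fibre. At most mass $\lambda/2$ is deleted in total, and the remaining event has the required property.
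\end{proof}

\section{Incidence estimate: Lower bound I}\label{sec3}

In this section, we attach a profile to a sequence of incidence configurations.

\begin{proposition}\label{prop1}
Fix $n$ and $\kappa\le n$. Suppose that, along a sequence $\de\to0$, there are $\mu$ and $E$ satisfying the hypotheses of Theorem \ref{inc} with $\e=o(1)$, and $\#E\le\de^{-\kappa}$. Then there is an $n$-profile with $F(\one)-F(\zero)\le\kappa$.
\end{proposition}

\begin{proof}
Discard the points with $\mu(x)<\de^3$; they contribute at most $\de^2\#E$ to \eqref{manyinc}. Give weight $\mu(x)$ to each pair $(x,y)$ with $y\in E$ and $y+\ga_\de(x)\in E$. Normalize the weights, and call the resulting random pair $(X,Y)$. Put $Y'=Y+\ga_\de(X)$. By \eqref{manyinc},
\begin{equation}\label{dom}
\Pr(X=x,Y=y),\ \Pr(X=x,Y'=y)\ \le\ \de^{-o(1)}\frac{\mu(x)}{\#E}\qquad(y\in E).
\end{equation}
These bounds survive conditioning on an event of probability $\de^{o(1)}$. Mutual information is at most the relative entropy with respect to any product measure, so they imply
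\begin{equation}\label{almostind}
I(X;Y)=o(R),\qquad I(X;Y')=o(R).
\end{equation}

\textit{First pigeonholing.} Write $X_b=[X]_b$. Apply Lemma \ref{pig} to the variables $X_b$ and $(X,\La_r(X,Y))$, with $b$ and the $r_j$ in a grid of $[0,1]$ whose mesh tends to $0$ slowly. Changing $b$ or $r$ by $o(1)$ changes the number of values and the largest probability by a factor $\de^{o(1)}$. So for all real $b$ and $r$, these variables satisfy
\[ \max_a\Pr(A=a)\le\de^{-o(1)}/\#\operatorname{supp}A. \]
Consequently, \emph{their entropies change by $o(R)$ if we condition further on an event of probability $\de^{o(1)}$}. The normalized entropies are Lipschitz in $b$ and $r$ up to $o(1)$. After passing to a subsequence, we can define
\[ \varphi(b)=\lim\frac{H(X_b)}R,\qquad F(r)=\lim\frac{H(\La_r(X,Y)\mid X)}R. \]

\textit{Further pigeonholings.} By the italicized statement, when we check a single instance of (P1)--(P5), we may assume that any given finite family of variables is uniform. This does not alter $F$, $\varphi$ or \eqref{almostind}.

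Clearly $F(\one)-F(\zero)\le\kappa$. Property (P1) follows from \eqref{dom}. Property (P2) holds because $R\De(r,r+vu_j)$ equals $H([t_j(X,Y)]_{r_j+v}\mid\La_r(X,Y),X)+o(R)$. By \eqref{almostind}, we also have
\begin{equation}\label{Xbranch}
H(X_{b+v}\mid X_b,Y)=H(X_{b+v}\mid X_b)+o(R)=(\varphi(b+v)-\varphi(b))R+o(R).
\end{equation}

\medskip
\fbox{Property (P3)} Let $\bar X=\de^aX_a$. We have $r_j\le\min\{ja,1\}$. By \eqref{taylor},
\[ t_j(\bar X,Y')=t_j(\bar X,Y)+t_j(\bar X,\ga(\bar X))+O(\de^{r_j}). \]
So $\La_r(\bar X,Y')$ and $\La_r(\bar X,Y)$ are equivalent given $X_a$. Also $Y_1'=Y_1+X$. We use \eqref{base}, then Lemma \ref{indep} for the pair $(X,Y')$, and then the equivalence just noted. Up to errors $o(R)$,
\begin{align*}
R\De(r,r+vu_1)&=H\big([Y'_1]_{a+v}\mid\La_r(\bar X,Y'),X\big)\\
&\ge H\big([Y'_1]_{a+v}\mid\La_r(\bar X,Y'),X_a\big)\\
&\ge H\big([Y'_1]_{a+v}\mid X_a,Y\big)=H(X_{a+v}\mid X_a,Y).
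\end{align*}
Now \eqref{Xbranch} gives (P3).

\medskip
For the last two properties, put
\[ \bar X=\de^bX_b,\qquad\Xi=\de^{-b}(X-\bar X)\in[0,1),\qquad C=(X_b,\La_r(\bar X,Y)). \]
The variable $C$ is a function of $(X_b,Y)$. By \eqref{base}, it is equivalent to $\La_r(X,Y)$ given $X$. The symbol $*$ will stand for a function of $(C,X)$, and $\{\cdot\}$ for the fractional part.

\medskip
\fbox{Property (P4)} Let $Z_j=\{\de^{-r_j}t_j(\bar X,Y)\}$ for $j\le l$. Since $r_1,\dots,r_l$ is a progression with difference $b$, \eqref{taylor} gives $\de^{-r_j}t_j(X,Y)=t_j(\Xi,Z)+*$. Thus, up to $o(R)$,
\begin{equation}\label{P4id}
R\De(r,r')=H([Z]_v\mid C,X),\qquad R\De(r'',r')=H([Z]_v\mid[\pi_\Xi Z]_v,C,X).
\end{equation}

Fix $0<w\le1-b$, and assume that $(X_b,Y)$ and $(X_{b+w},Y)$ are uniform. Let $h=\lfloor l/m\rfloor$. Let $\mathbf X=(X^1,\dots,X^h)$ consist of conditionally independent copies of $X$ given $(X_b,Y)$, and let $\Xi^1,\dots,\Xi^h$ be the corresponding copies of $\Xi$. Then
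\[ I(\mathbf X;Y\mid X^i)\le I(\mathbf X;Y\mid X_b)\le hI(X;Y\mid X_b)=o(R). \]
Since $b$ is good, uniformity and \eqref{Xbranch} show that each value of $X_{b+w}$ has conditional probability at most $\de^{\si w-o(1)}$ given $(X_b,Y)$. So the $\Xi^i$ are $\de^w$-separated with probability $1-o(1)$.

Apply Lemma \ref{trans} to the law of $Z$ given $(C,\mathbf X)$, and then apply Lemma \ref{indep}:
\begin{align*}
H([Z]_v\mid C,X^1)&\ge H([Z]_v\mid C,\mathbf X)\\
&\ge\sum_{i=1}^hH([Z]_v\mid[\pi_{\Xi^i}Z]_v,C,\mathbf X)-O(wR)-o(R)\\
&\ge\sum_{i=1}^hH([Z]_v\mid[\pi_{\Xi^i}Z]_v,C,X^i)-O(wR)-o(R).
\end{align*}
By \eqref{P4id}, this says $\De(r,r')\ge h\De(r'',r')-O(w)$. Let $w\to0$.

\medskip
\fbox{Property (P5)} Put $\rho=\de^b$ and
\[ Z_1=\{\de^{-a}t_j(\bar X,Y)\},\qquad Z_2=\frac{\{\de^{-a-b}t_{j+1}(\bar X,Y)\}}{j+1},\qquad W=Z_2-\Xi Z_1. \]
The point $Z=(Z_1,Z_2)$ lies on the line with slope $\Xi$ and intercept $W$. For $i<j$, the variable $C$ determines $t_i(\bar X,Y)$ to within $\de^a$. So \eqref{taylor} gives
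\[ \de^{-a}t_j(X,Y)=Z_1+*+O(\rho),\qquad\de^{-a-b}t_{j+1}(X,Y)=(j+1)W+*+O(\rho). \]
Hence, for $0\le v\le b$ and up to $o(R)$,
\begin{equation}\label{P5id}
R\De(r,r+v(u_j+u_{j+1}))=H([Z]_v\mid C,X),\qquad R\De(r,r+bu_{j+1})=H([W]_b\mid C,X).
\end{equation}

Let $v$ range over a finite $\theta b$-dense subset of $[0,b]$ that contains $0$ and $b$. Assume that $(C,[Z]_v)$, $(C,[Z]_b,[\Xi]_v)$ and $(C,[\Xi]_b,[W]_b)$ are uniform for these $v$. Fix a value of $C$; this is the planar slice. Let $\cP$ be the family of $\rho$-squares in which $Z$ can lie. By \eqref{P5id} and the hypothesis of (P5), the proportion of $\cP$ inside a dyadic $\de^v$-square is at most
\[ 2^{-H([Z]_v|C)+o(R)}\le\de^{tv-\theta b-o(1)}. \]
So $\cP$ is a $(\rho,t,\rho^{-4\theta})$-set.

For $p\in\cP$, consider the values of $[\Xi]_b$ that occur together with $Z\in p$. For each of them, select one accompanying value of $[W]_b$. This gives a family $\cT(p)$ of tubes meeting $p$, with $\#\cT(p)=2^{H([\Xi]_b|C,[Z]_b)+o(R)}$. Since $(C,Z)$ is a function of $(X_b,Y)$, \eqref{Xbranch} gives
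\begin{equation}\label{slopes}
H([\Xi]_v\mid C,[Z]_b)\ge H(X_{b+v}\mid X_b)-o(R)\ge\si vR-o(R).
\end{equation}
So $\cT(p)$ is a $(\rho,\si,\rho^{-2\theta})$-set. After passing to a proportion $\gtrsim1/R$ of $\cP$, the numbers $\#\cT(p)$ are comparable. The total number of tubes is at most $2^{H([\Xi]_b,[W]_b|C)+o(R)}$. Theorem \ref{RW} therefore gives
\[ H([\Xi]_b,[W]_b\mid C)\ge H([\Xi]_b\mid C,[Z]_b)+(\bP(t)-\e)bR-o(R). \]
By \eqref{slopes}, the first term on the right is at least $H([\Xi]_b\mid C)-o(R)$. Hence
\[ H([W]_b\mid C,[\Xi]_b)\ge(\bP(t)-\e)bR-o(R). \]
Up to $O(1)$, $[W]_b$ is a function of $(X_{2b},Y)$. So Lemma \ref{indep}, with $X_*=X_{2b}$, lets us replace $[\Xi]_b$ by $X$ in the conditioning. By \eqref{P5id}, this proves (P5).
\end{proof}

\section{Incidence estimate: Lower bound II}\label{sec4}

In this section, we solve the optimization problem for profiles.

\begin{proposition}\label{prop2}
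For every $\eta>0$ there is $n_0(s,\eta)$ such that every $n$-profile with $n\ge n_0$ satisfies $F(\one)-F(\zero)>(1-\eta)n$.
\end{proposition}

Theorem \ref{inc} follows at once. If it failed for some $n\ge n_0$, then Proposition \ref{prop1} with $\kappa=(1-\eta)n$ would contradict Proposition \ref{prop2}.

Suppose that Proposition \ref{prop2} fails for $n$-profiles $(F_n,\varphi_n)$, along an infinite set of values of $n$. We take all limits in $n$ along a fixed free ultrafilter on this set. Put
\[ \varphi=\lim\varphi_n,\qquad M(a)=\lim\frac{F_n(a\one)-F_n(\zero)}n. \]
Then $M$ is nondecreasing and $1$-Lipschitz, with $M(0)=0$ and $M(1)\le1-\eta$.

Fix $\tau\in(0,1]$. From now on, a pattern is an infinite sequence in $[0,\tau]$ that is eventually equal to $\tau$. For two patterns, let $\De(r,r')$ be the limit of $F_n(r')-F_n(r)$, where both sequences are truncated after $n$ terms. Properties (P1)--(P3) pass to the limit.

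Call $b$ a \emph{limit slope} if $b=\lim b_n$, with $b_n$ good for $\varphi_n$. There are arbitrarily small positive limit slopes. Indeed, for small $\beta>0$, let $b_n$ minimize $\varphi_n(b)-\si b$ on $[\beta,1]$. Then $\si b_n\le\varphi_n(b_n)-\si b_n\le\beta$, so $b_n$ is good and $\beta\le b_n\le\beta/\si$.

The patterns to which we apply (P4) and (P5) below depend continuously on $b>0$ in the $\ell^1$ norm. By (P2), both properties therefore hold for these patterns at positive limit slopes, with $\theta/2$ in place of $\theta$.

Let $J=[a,a']\subset[0,\tau]$ and $m\ge1$. A \emph{tail} for $J$ is a sequence $q=(q_i)_{i>m}$ in $[a',\tau]$ that is eventually equal to $\tau$. Define
\[ K_m(J;q)=\De\big((\underbrace{a,\dots,a}_m,q),(\underbrace{a',\dots,a'}_m,q)\big). \]
By (P2), this is nonincreasing in $q$. For a fixed tail, it is additive over the subintervals of $J$. Let
\[ \kappa_m(J)=\sup\sum_iK_m(J_i;q^i), \]
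where the supremum is over all finite partitions of $J$ into intervals $J_i$ and all tails $q^i$ for $J_i$. Put $K_0=\kappa_0=0$.

\begin{lemma}\label{dens}
There are measurable functions $e_j:[0,\tau]\to[0,1]$ such that $\kappa_m(J)=\int_J(e_1+\dots+e_m)$ for all $m$ and $J$. Moreover, $\int_0^\tau e_1\ge s\tau$.
\end{lemma}

Let $S=S_\tau$ be the set of $a\in[0,\tau]$ such that $e_j(a)>0$ for some $j$. The next lemma is where the planar estimate enters.

\begin{lemma}\label{recur}
For almost every $a$, if $e_j(a)>0$, then $e_{j+1}(a)\ge\min\{e_j(a)+\si,1\}$. Consequently, $(e_1+\dots+e_m)/m$ tends to the indicator function of $S$ almost everywhere.
\end{lemma}

\begin{lemma}\label{triangle}
For $0<u<\tau$, we have $|S\cap[\tau-u,\tau]|\ge s^2u/2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop2} assuming Lemmas \ref{dens}--\ref{triangle}]
Let $J=[a,a']$, and let $q$ be a tail for $J$. In the $n$-th profile, lower all the $q_i$ to $a'$; by (P2), this can only increase the difference that defines $K_m(J;q)$. Then apply (P4) with $b=0$ and $l=n$. In the limit, we get
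\[ K_m(J;q)\le m(M(a')-M(a)). \]
The same bound follows for $\kappa_m(J)$. Thus $M'\ge(e_1+\dots+e_m)/m$ almost everywhere on $[0,\tau]$. By Lemma \ref{recur}, $M'=1$ almost everywhere on $S_\tau$.

The function $M$ does not depend on $\tau$. So Lemma \ref{triangle} shows that no $\tau\in(0,1]$ is a Lebesgue density point of $\{M'<1\}$. Hence $M'=1$ almost everywhere, which contradicts $M(1)\le1-\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dens}]
Partitions can be concatenated, and an interval of a partition can be split while keeping its tail. So $\kappa_m$ is additive. Raising the $m$-th coordinate first, we see that
\begin{equation}\label{chain}
K_m(J;q)=\De\big((a,\dots,a,a,q),(a,\dots,a,a',q)\big)+K_{m-1}(J;(a',q)).
\end{equation}
The first term on the right lies in $[0,|J|]$. Also, $K_{m-1}(J;(q_m,q))\le K_{m-1}(J;(a',q))$ for $q_m\ge a'$. Hence $0\le\kappa_m(J)-\kappa_{m-1}(J)\le|J|$, and we let $e_m$ be the density of $\kappa_m-\kappa_{m-1}$.

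If $0<a<a'\le\min\{2a,\tau\}$, then $q_i=\min\{ia,\tau\}$, $i\ge2$, is a tail for $[a,a']$. By (P3), $K_1([a,a'];q)\ge\varphi(a')-\varphi(a)$. Summing over such intervals gives $\int_0^\tau e_1\ge\varphi(\tau)\ge s\tau$.
\end{proof}

The other two lemmas rest on the following product structure. For $J=[a,a']$ and $b>0$, put
\[ \err_j(J,b)=\kappa_j(J)-K_j(J;q)\ge0,\qquad\text{where }q_i=\min\{a'+(i-j)b,\tau\}. \]

\begin{lemma}\label{product}
Fix $j\ge1$.
\begin{enumerate}
\item[(a)] If $\mathcal J_b$ is a partition of $[0,\tau]$ into intervals of length at most $2b$, then $\sum_{J\in\mathcal J_b}\err_j(J,b)\to0$ as $b\to0$.
\item[(b)] Let $[c,c']\subset J=[a,a']$. Let $r$ be a pattern with $r_j=c$, with $r_i\le c$ for $i<j$, and with $r_i\le a'+(i-j)b$ for $i>j$. Then
\[ \De(r,r+(c'-c)u_j)\ge\int_c^{c'}e_j-\err_j(J,b). \]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given $\e>0$, choose a partition $\{J_i\}$ of $[0,\tau]$ and tails $q^i$ with $\sum_iK_j(J_i;q^i)\ge\kappa_j([0,\tau])-\e$. Choose $N$ such that all these tails equal $\tau$ beyond the index $N$.

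Suppose that $J\in\mathcal J_b$, $J\subset J_i$ and $\max J+Nb\le\max J_i$. Then the tail $q$ in the definition of $\err_j(J,b)$ satisfies $q\le q^i$, so $K_j(J;q)\ge K_j(J;q^i)$. Such intervals $J$ cover $J_i$, except for two end intervals of length $O(Nb)$. The function $K_j(\cdot\,;q^i)$ is additive and at most $j$ times the length. So the upper limit of the sum in (a) is at most $\e$.

(b) By (P2), we may assume that $r_i=c$ for $i<j$ and $r_i=q_i$ for $i>j$. By \eqref{chain}, the left side is then at least $K_j([c,c'];q)-\kappa_{j-1}([c,c'])$. The function $\kappa_j-K_j(\cdot\,;q)$ is nonnegative and additive on the subintervals of $J$. So $K_j([c,c'];q)\ge\kappa_j([c,c'])-\err_j(J,b)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{recur}]
If $e_j>0$ and $e_{j+1}<\min\{e_j+\si,1\}$, then $e_{j+1}<\bP(e_j+e_{j+1})$. So if the first claim fails, there are $t\in(0,2]$, $\e>0$ and a set $A$ of positive measure on which
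\[ e_j+e_{j+1}\ge t,\qquad e_{j+1}\le\bP(t)-2\e. \]
Let $\theta=\theta(\si,t,\e)$. Divide $[0,\tau]$ into intervals of length $2b$, with a possibly shorter one at the right end. For $a_*$ in the interval $J$ of this partition, put
\[ g_b(a_*)=\frac1b\sum_{i\le j+1}\Big(\err_i(J,b)+\int_J|e_i-e_i(a_*)|\Big). \]
By Lemma \ref{product}(a) and the continuity of translation in $L^1$, we have $\int g_b\to0$ as $b\to0$. So we can choose a limit slope $b>0$ and a point $a_*\in A$ such that $g_b(a_*)<\min\{\theta/2,\e\}$ and $J=[a,a+2b]$ with $a+2b<\tau$. Define a pattern by
\[ r_i=a\quad(i\le j),\qquad r_i=\min\{a+(i-j)b,\tau\}\quad(i>j). \]

\textit{Lower bound.} Let $0\le v\le b$. Starting from $r$, raise the coordinate $j+1$ by $v$, and then the coordinate $j$ by $v$. Lemma \ref{product}(b) applies to both steps and gives
\begin{align*}
\De(r,r+v(u_j+u_{j+1}))&\ge\int_{a+b}^{a+b+v}e_{j+1}+\int_a^{a+v}e_j-\err_{j+1}(J,b)-\err_j(J,b)\\
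&\ge tv-\theta b/2.
\end{align*}
By (P5), $\De(r,r+bu_{j+1})\ge(\bP(t)-\e)b$.

\textit{Upper bound.} The sequence $q=(r_i)_{i>j+1}$ is a tail for $J$, so $K_{j+1}(J;q)\le\int_J(e_1+\dots+e_{j+1})$. We compute $K_{j+1}(J;q)$ in three stages. First raise the coordinate $j+1$ from $a$ to $a+b$, arriving at $r$. Then raise it to $a+2b$. Finally, raise the coordinates $j,j-1,\dots,1$ from $a$ to $a+2b$, in this order. Lemma \ref{product}(b) bounds the first and third stages from below. For the second stage, this leaves
\[ \De(r,r+bu_{j+1})\le\int_{a+b}^{a+2b}e_{j+1}+\sum_{i\le j+1}\err_i(J,b)<(\bP(t)-\e)b. \]
The two bounds are contradictory, which proves the first claim. It implies that, at almost every point of $S$, we have $e_j=1$ for all large $j$. This gives the second claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{triangle}]
Let $b>0$ be a small limit slope, and let $L=\lfloor u/b\rfloor$. Put $J_i=[\tau-ib,\tau-(i-1)b]$. For $0\le l\le L$, define the pattern
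\[ r^l_j=\tau-(l+1-j)b\quad(j\le l),\qquad r^l_j=\tau\quad(j>l). \]
We estimate $\De(r^L,r^0)$ in two ways.

\medskip
\fbox{Slanted lines} From $r^l$ to $r^{l-1}$, the first $l$ coordinates increase by $b$, and the $j$-th coordinate runs through $J_{l+1-j}$. Fix $m$. For $l\ge m$, apply (P4) with $r=r^l$ and $v=b$. To bound $\De(r'',r^{l-1})$, raise the coordinates $m,m-1,\dots,1$ in this order. Lemma \ref{product}(b) applies at each step, so
\[ \De(r^l,r^{l-1})\ge\lfloor l/m\rfloor\sum_{j\le m}\Big(\int_{J_{l+1-j}}e_j-\err_j(J_{l+1-j},b)\Big). \]
Multiply by $b$ and sum over $m\le l\le L$. For $a\in J_{l+1-j}$, we have $b\lfloor l/m\rfloor=(\tau-a)/m+O(b)$. The error terms vanish in the limit, by Lemma \ref{product}(a). Thus
\[ \liminf_{b\to0}\,b\De(r^L,r^0)\ge\int_{\tau-u}^\tau(\tau-a)\frac{e_1(a)+\dots+e_m(a)}m\,da. \]
As $m\to\infty$, the right side tends to $\int_{S\cap[\tau-u,\tau]}(\tau-a)\,da$, by Lemma \ref{recur}.

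\medskip
\fbox{Horizontal lines} Put $\tilde r^i_j=\max\{r^L_j,\tau-ib\}$, so that $\tilde r^L=r^L$ and $\tilde r^0=r^0$. From $\tilde r^i$ to $\tilde r^{i-1}$, the first $L+1-i$ coordinates run through $J_i$. The others are fixed and form a tail for $J_i$. Hence
\[ \De(\tilde r^i,\tilde r^{i-1})\le\kappa_{L+1-i}(J_i)\le(L+1-i)\,|S\cap J_i|. \]
For $a\in J_i$, we have $b(L+1-i)\le a-\tau+u+b$. Summing over $i$ gives
\[ \limsup_{b\to0}\,b\De(r^L,r^0)\le\int_{S\cap[\tau-u,\tau]}(a-\tau+u)\,da. \]

\medskip
Now let $G(u)=\int_0^u|S\cap[\tau-v,\tau]|\,dv$. Integrating by parts, the lower bound equals $uG'(u)-G(u)$ and the upper bound equals $G(u)$. So $uG'(u)\le2G(u)$ for $0<u<\tau$, which means that $G(u)/u^2$ is nonincreasing. By Lemma \ref{dens}, $|S|\ge s\tau$, and therefore
\[ G(\tau)=\int_Sa\,da\ge\frac{s^2\tau^2}2. \]
We conclude that $u\,|S\cap[\tau-u,\tau]|\ge G(u)\ge s^2u^2/2$.
\end{proof}

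\section{Mean value estimate}\label{sec5}

\begin{proof}[Proof of Theorem \ref{mean}]
We may assume that $T$ is large and $\eta<1$. Take $n$ and $\e$ from Theorem \ref{inc}, applied with $\eta/2$. Let $\de=2^{-R}\sim1/T$, $K=\lceil3n/\e\rceil+1$ and $p=2K$. If $\mu$ has mass at most $\de^{\e/2}$, the estimate is trivial. Otherwise, normalize $\mu$ and round it to $\de\Z\cap[0,1)$. The resulting measure $\mu_\de$ satisfies the hypothesis of Theorem \ref{inc}.

Let $\Pi_k$ be the mass function of a sum of $k$ independent copies of $\ga_\de(X)$, where $X$ has law $\mu_\de$. Majorize the indicator function of $\{|\xi|\le T\}$ by $\psi(\xi/T)$, where $\psi\ge0$ is a Schwartz function and $\widehat\psi$ has compact support. Expanding the $p$-th power shows that the integral in the theorem is
\[ \lesssim T^n\sum_{w\in\de\Z^n,\ |w|\lesssim\de}\ \sum_y\Pi_K(y)\Pi_K(y+w)\lesssim T^n\|\Pi_K\|_2^2. \]
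So it suffices to prove that
\begin{equation}\label{flat}
\|\Pi_K\|_2^2\lesssim R^2\de^{(1-\eta/2)n}.
\end{equation}

The norms $\|\Pi_k\|_2$ are nonincreasing in $k$. If each step from $k=1$ to $k=K$ gains a factor $\de^{\e/3}$, then \eqref{flat} holds. Otherwise, there is $k<K$ such that $\Pi=\Pi_k$ and $\Pi'=\Pi_{k+1}$ satisfy $\|\Pi'\|_2\ge\de^{\e/3}\|\Pi\|_2$. We have
\[ \sum_{x,y}\mu_\de(x)\Pi(y)\Pi'(y+\ga_\de(x))=\|\Pi'\|_2^2\gtrsim\de^n. \]
Values of $\Pi$ or $\Pi'$ below $\de^{3n}$ contribute at most $2\de^{3n}$ to this sum. By dyadic pigeonholing, there are sets $E_1$ and $E_2$, on which $\Pi\sim\lambda_1$ and $\Pi'\sim\lambda_2$ respectively, such that
\[ \lambda_1\lambda_2\,\mathcal I\gtrsim R^{-2}\|\Pi'\|_2^2,\qquad\text{where }\mathcal I=\sum_x\mu_\de(x)\#\{y\in E_1:y+\ga_\de(x)\in E_2\}. \]

Note that $\|\Pi'\|_2^2\ge\de^{\e/3}\|\Pi\|_2\|\Pi'\|_2\gtrsim\de^{\e/3}\lambda_1\lambda_2(\#E_1\#E_2)^{1/2}$. Hence $\mathcal I\gtrsim R^{-2}\de^{\e/3}(\#E_1\#E_2)^{1/2}$. Since also $\mathcal I\le\min_i\#E_i$, we get $\mathcal I\gtrsim R^{-4}\de^{2\e/3}\max_i\#E_i$. So $E=E_1\cup E_2$ satisfies \eqref{manyinc}, and Theorem \ref{inc} gives $\#E\ge\de^{-(1-\eta/2)n}$.

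On the other hand, $\lambda_i\mathcal I\le\lambda_i\#E_i\lesssim1$ for $i=1,2$. So both $\lambda_1$ and $\lambda_2$ are $\gtrsim R^{-2}\|\Pi'\|_2^2$, and $\#E\lesssim R^2\|\Pi'\|_2^{-2}$. Comparing the two bounds for $\#E$ proves \eqref{flat}.
\end{proof}

\section{Oscillatory integrals}\label{sec6}

We need two standard facts about analytic functions.

\begin{lemma}\label{rank}
If $\Phi$ has rank at least $k$, then
\[ D(x,y_1,\dots,y_k):=\det\big(\partial_x^j\partial_y\Phi(x,y_i)\big)_{1\le i,j\le k} \]
is not identically zero.
\end{lemma}
\begin{proof}
Let $v(x)=\partial_x\partial_y\Phi(x,\cdot)$. If $D\equiv0$, then the functions $v(x),\dots,v^{(k-1)}(x)$ are linearly dependent for every $x$. Let $m<k$ be maximal such that $v,\dots,v^{(m-1)}$ are independent at some point. Near that point, $v$ satisfies a linear differential equation of order $m$ with scalar coefficients. So $v(x)$ stays in a space of dimension $m$, first locally and then, by analyticity, for all $x$.
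\end{proof}

\begin{lemma}\label{sub}
Let $D\not\equiv0$ be real-analytic near $[0,1]^d$. There is $c=c(s,D)>0$ such that, for $\lambda\ge1/T$, every product of $d$ $(T,s)$-measures gives mass $\lesssim\lambda^c$ to $\{|D|\le\lambda\}$.
\end{lemma}
\begin{proof}
We may assume that $\lambda$ is small. By compactness, there is $N$ with $\max_{|\alpha|\le N}|\partial^\alpha D|\gtrsim1$ on $[0,1]^d$. Put $\lambda_0=\lambda$ and $\lambda_{i+1}=\lambda_i^{s/4}$. At a point where $|D|\le\lambda$, there are $i<N$, a derivative $g$ of $D$ of order $i$, and a coordinate direction $m$, such that $|g|\le\lambda_i$ and $|\partial_mg|>\lambda_{i+1}$.

On each line in the direction $m$, the set defined by these two conditions is covered by $O(1/\lambda_{i+1})$ intervals of length $O(\lambda_i/\lambda_{i+1})$. Its mass is therefore $\lesssim\lambda_i^s\lambda_{i+1}^{-2}=\lambda_i^{s/2}$. Sum over $i$, $g$ and $m$.
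\end{proof}

\begin{proof}[Proof of Theorem \ref{phase}]
The operator with kernel $e^{iT\Phi}$ has norm at most $1$ from $L^1(\nu)$ to $L^\infty(\mu)$. By the Riesz--Thorin theorem, it suffices to prove power decay of the integral, which we call $\mathcal S$, when $|f|,|g|\le1$. Set
\[ \eta=\frac{s^2}{100},\qquad n\ge\max\Big\{n_0\Big(\frac s2,\eta\Big),\frac{20}s\Big\},\qquad k=\Big\lfloor\frac{sn}{10}\Big\rfloor\ge\frac{sn}{20}. \]
Let $p$ be given by Theorem \ref{mean} for $(s/2,\eta,n)$. Let $\lambda=T^{-\e_1}$, where $0<\e_1<1/(4n)$ will be chosen at the end, and assume that $T$ is large. By H\"older's inequality,
\begin{equation}\label{holder}
|\mathcal S|^{2k}\le\int\Big|\int e^{iT\phi_y(x)}\,d\mu(x)\Big|\,d\nu^{2k}(y),\qquad\phi_y(x)=\sum_{i=1}^k\big(\Phi(x,y_i)-\Phi(x,y_{k+i})\big).
\end{equation}

\textit{Decomposing $\mu$.} Start with $A=[0,1)$; the point $1$ has mass at most $T^{-s}$ and can be ignored. While $\mu(A)\ge\lambda$, choose a dyadic interval $Q$ of length $\ell\in[T^{-1},T^{-1/n}]$ that maximizes $\mu(A\cap Q)\ell^{-s/2}$. Remove the piece $A_Q=A\cap Q$ from $A$, and repeat. Comparison with the longest allowed intervals gives
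\[ \ell^{s/2}\ge\mu(A_Q)\ell^{-s/2}\ge\tfrac12\lambda T^{-1/n}\ge T^{-3/(2n)}. \]
So the process stops, and every piece satisfies $\ell\ge T^{-3/(sn)}$. In particular, $\ell^k\ge T^{-1/2}$.

Let $x_Q$ be the left endpoint of $Q$. Let $\mu_Q$ be the restriction of $\mu$ to $A_Q$, normalized and rescaled to $[0,1]$. By maximality, $\mu_Q(B(x,\varrho))\lesssim\varrho^{s/2}$ for $\varrho\ge1/(T\ell)$. Put
\[ G_Q(\xi)=\int e^{i\xi\cdot\ga(x)}\,d\mu_Q(x),\qquad\xi_Q(y)=\Big(\frac{T\ell^j\phi_y^{(j)}(x_Q)}{j!}\Big)_{j\le n}. \]
Then $|\xi_Q(y)|\lesssim T\ell$. The remainder in Taylor's formula is $O(T\ell^{n+1})=O(\lambda)$, so \eqref{holder} gives
\begin{equation}\label{pieces}
|\mathcal S|^{2k}\lesssim\lambda+\sum_Q\mu(A_Q)\,\nu^{2k}\{y:|G_Q(\xi_Q(y))|\ge\lambda\}.
\end{equation}

\textit{Counting large values.} A constant multiple of $\mu_Q$ is a $(CT\ell,s/2)$-measure, where $C$ is any fixed large constant. The function $G_Q$ is $O(1)$-Lipschitz. By Theorem \ref{mean}, the set $\{|\xi|\lesssim T\ell:|G_Q(\xi)|\ge\lambda\}$ is covered by
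\begin{equation}\label{cubes}
\lesssim\lambda^{-p-n}T^{\eta n}
\end{equation}
unit cubes.

\textit{The mass of one cube.} Let $D$ be as in Lemma \ref{rank}. If $x\in Q$ and $|D(x_Q,y_1,\dots,y_k)|\le\lambda$, then $|D(x,y_1,\dots,y_k)|\le2\lambda$. By Lemma \ref{sub}, such $y$ contribute $O(\lambda^c)$ to the sum in \eqref{pieces}.

For the remaining $y$, fix $y_{k+1},\dots,y_{2k}$, and divide $[0,1]^k$ into $O(\lambda^{-2k})$ boxes of side about $\lambda^2$. The map
\[ (y_1,\dots,y_k)\mapsto\big(\phi_y^{(j)}(x_Q)\big)_{j\le k} \]
has Jacobian $D(x_Q,\cdot)$. Consider a box that contains a point with $|D|>\lambda$. At that point, the least singular value of the derivative is $\gtrsim\lambda$, and the derivative varies by $O(\lambda^2)$ on the box. So the map multiplies distances in the box by a factor $\gtrsim\lambda$. The points of the box that $\xi_Q$ sends into a given unit cube therefore form a set of diameter
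\[ \lesssim\lambda^{-1}(T\ell^k)^{-1}\le\lambda^{-1}T^{-1/2}. \]
Summing over the boxes, each unit cube receives mass $\lesssim\lambda^{-3k}T^{-sk/2}$ from the remaining $y$.

Combine this with \eqref{pieces} and \eqref{cubes}. Since $k\le n$ and $sk/2\ge s^2n/40$, we obtain
\[ |\mathcal S|^{2k}\lesssim\lambda+\lambda^c+\lambda^{-p-4n}T^{-s^2n/100}. \]
For small $\e_1$, the right side is bounded by a negative power of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{paley}]
As before, we may assume that $|f|,|g|\le1$, and we may ignore the point $1$. For $m\in\{\pm2,\pm3\}$, the phase $\Phi_m(x,y)=\ln|m+y-x|$ is analytic near $[0,1]^2$. It has infinite rank, since the functions $(m+y-x)^{-2}$ of $y$ have distinct poles. Let $\e\in(0,1)$ be an exponent for which Theorem \ref{phase} holds for these four phases. It depends only on $s$.

The Whitney decomposition divides $[0,1)^2$ into a neighbourhood of the diagonal of width $O(T^{-\e/2})$, and $O(T^{\e/2})$ dyadic squares $Q\times(Q+m|Q|)$ with $m\in\{\pm2,\pm3\}$. The neighbourhood has mass $\lesssim T^{-s\e/2}$. After rescaling a square to $[0,1)^2$, the phase becomes $\Phi_m$ plus a constant, and the restricted measures are still $(T,s)$-measures. So each square contributes $O(T^{-\e})$, and the total is $O(T^{-s\e/2})$.
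\end{proof}

\begin{proof}[Proof of Corollaries \ref{fup} and \ref{fdim}]
For Corollary \ref{fup}, apply Theorem \ref{paley} with $T=1/h$ to the restrictions of $C^{-1}h^{s-1}\,dx$ to $A_1$ and $A_2$.

For Corollary \ref{fdim}, Frostman's lemma gives nonzero measures of some dimension $s>0$ on compact subsets of $A$ and $B$. By analyticity, $\Phi$ has infinite rank on every subrectangle. After rescaling, Theorem \ref{phase} with $f=g=1$ shows that the image of the product measure under $\Phi$ has power Fourier decay. Finally, the phase $\psi(x+y)$ has finite rank only if $\psi''$ solves a linear differential equation with constant coefficients. This is not the case for the three functions listed.
\end{proof}

\end{document}
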